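\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\qs}{\mathbb Q}
\newcommand{\cs}{\mathbb C}
\newcommand{\ps}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Res}{Res}

\title[Deciding the existence of Tutte's invariants]{Deciding the existence of Tutte's invariants:\\ separated variables and common composites}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Invariants, separation of variables, rational functions, monodromy, lattice walks}

\begin{document}

\begin{abstract}
An irreducible polynomial $K(x,y)$ has \emph{invariants} if it divides the numerator of a difference $I(x)-J(y)$ of non-constant rational functions. Bernardi, Bousquet-M\'elou and Raschel used this notion to count lattice walks, with $K$ quadratic in each variable. In higher degree, deciding whether invariants exist was an open problem. It contains the question of whether two rational functions have a common composite, and that of whether a quadrant model with large steps has a finite orbit.

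We solve this problem in characteristic zero. By following the poles of an invariant along the orbit, we first prove that the minimal invariant factors as $A\circ U$, where the degree of $U$ is polynomially bounded in that of $K$, and the Galois closure of $A$ has genus $0$ or $1$. We then bound the degree of the minimal invariant by a computable function of the degree of $K$ and of the degree of its field of coefficients. This yields an algorithm.
\end{abstract}

\maketitle

\section{Introduction}

We consider an irreducible polynomial $K(x,y)$ over a field of characteristic zero, and ask whether its variables can be separated: do there exist non-constant rational functions $I$ and $J$ such that
\begin{equation}\label{eq:inv}
I(x)=J(y)\qquad\text{on the curve } K(x,y)=0\,?
\end{equation}
As in the work of Bernardi, Bousquet-M\'elou and Raschel~\cite{BBMR}, who adapted a notion of Tutte~\cite{Tutte}, we call $K$ the \emph{kernel} and $(I,J)$ a pair of \emph{invariants}. A candidate pair can be checked by one division, so a search will find invariants when they exist. The difficulty is to know when to stop. The degree of $K$ alone does not tell, since there are conics whose smallest invariant has arbitrarily large degree.

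\medskip
\noindent{\bf One question in three settings.}
\begin{itemize}
\item \emph{Separation of variables.} If $I$ and $J$ are required to be polynomials, an algorithm was given by Buchacher, Kauers and Pogudin~\cite{BKP}. For rational functions, Buchacher~\cite{Bu1} designed a semi-algorithm, which need not terminate when there is no solution.
\item \emph{Common composites.} Given rational functions $F(z)$ and $G(z)$, one asks if $I\circ F=J\circ G$ for some non-constant $I$ and $J$. Equivalently, one wants the intersection of the fields generated by $F$ and by $G$. For polynomials in characteristic zero this is classical: if there is a common composite, there is one of degree $\operatorname{lcm}(\deg F,\deg G)$; see~\cite{Eng,BWZ}. The proof rests on total ramification at infinity, which rational functions lack.
\item \emph{Lattice walks.} Several methods for counting quadrant walks require a certain \emph{orbit} to be finite, and this is equivalent to~\eqref{eq:inv}. For small steps, $K$ has degree at most $2$ in each variable, and the question becomes a torsion problem on a curve of genus at most one; see~\cite{HS,EHR,DR}. For large steps, there are tests that prove infiniteness in many cases~\cite{BBM}, but they do not form a decision procedure.
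\end{itemize}
To our knowledge, no algorithm was known for any of these three problems in general.

\medskip
\noindent{\bf Contents of the paper.}
Let $K$ have degree at most $d$ in each variable. If it has invariants, there is a \emph{minimal} one $I$, of which all other invariants in $x$ are rational functions (Section~\ref{sec:first}). After an example (Section~\ref{sec:ex}), we prove the following results.
\begin{itemize}
\item In each fibre of $I$, the multiplicities are almost constant, or almost all large (Section~\ref{sec:poles}).
\item We have $I=A\circ U$, where $\deg U\le 10^{37}d^{48}$ and the Galois closure of $A$ has genus at most one (Theorem~\ref{thm:structure}). Thus very large invariants always come from power maps, Chebyshev polynomials or isogenies of elliptic curves.
\item If the coefficients of $K$ lie in an extension of degree $D$ of $\qs$, or of $\qs(t_1,\dots,t_r)$, then $\deg I\le N(d,D)$ for a computable function $N$ (Theorem~\ref{thm:bound}). The size of the coefficients plays no role.
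\item The three problems above are decidable (Sections~\ref{sec:algo} and~\ref{sec:appl}).
\end{itemize}
Our bounds are far too large for practical use, and we have not tried to optimize them.

\medskip
\noindent{\bf Origin of the method.}
As in~\cite{BBMR}, we use the fact that invariants are symmetric functions of a finite orbit~\cite[Thm.~4.6]{BBMR}. This equips the fibres of $I$ with a connected graph of bounded valency. Our study of multiplicities along this graph resembles the propagation of poles in~\cite[Lem.~4.13]{BBMR}. That argument serves there to rule out decoupling functions, and was refined in~\cite{Bu1} to keep track of multiplicities. We consider all invariants $1/(I-b)$ at once. Our main new step is to propagate poles between \emph{distant} vertices, at a cost that depends on the size of a sphere but not on its radius.

Other ingredients are borrowed. We use the isoperimetric argument of Coulhon and Saloff-Coste~\cite{CSC}. That small cuts make a transitive graph one-dimensional is the theme of~\cite{DVM}. The use of genus bounds to force almost constant multiplicities appears in the work of Neftin and Zieve on indecomposable covers~\cite{NZ}. The two substantial theorems that we quote are a bound on minimal degrees of primitive groups (Section~\ref{sec:blocks}) and Merel's theorem (Section~\ref{sec:bound}).

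\section{First steps: orbits and monodromy}\label{sec:first}

Let $k$ be a field of characteristic zero. We fix an integer $d\ge2$ and write $\Delta=d^2$.

\begin{Definition}
A \emph{kernel} is an irreducible polynomial $K\in k[x,y]$ whose degree in each variable lies between $1$ and $d$. Two non-constant functions $I\in k(x)$ and $J\in k(y)$ are \emph{invariants} of $K$ if $K$ divides the numerator of $I(x)-J(y)$.
\end{Definition}

Let $x_0$ be transcendental over $k$, and let $\Omega$ be an algebraic closure of $k(x_0)$. Since $K$ has no factor in a single variable, even over $\bar k$, a solution $(u,v)\in\Omega^2$ of $K=0$ has either two transcendental coordinates or none. Two distinct transcendental elements $u,u'$ of $\Omega$ are \emph{adjacent} if $K(u,v)=K(u',v)=0$ for some $v$. Each element has at most $\Delta$ neighbours, and $k$-automorphisms of $\Omega$ preserve adjacency. The \emph{orbit} $\cO$ is the connected component of $x_0$. We regard it as a graph.

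The next result extends~\cite[Thm.~4.6]{BBMR}. It is known~\cite{Fried,BH}, and we include the short proof.

\begin{Proposition}\label{prop:orbit}
The kernel has invariants if and only if $\cO$ is finite. If $|\cO|=n$, there is a pair of invariants $(I,J)$ such that $I$ has degree $n$ and
\[
\cO=\{u\in\Omega: I(u)=I(x_0)\}.
\]
Every other invariant in $x$ is a rational function of $I$.
\end{Proposition}

\begin{proof}
An invariant in $x$ takes the same value at adjacent elements, so its degree is at least $|\cO|$.

Conversely, assume $|\cO|=n$ and let $\Pi(T)=\prod_{u\in\cO}(T-u)$. A $k$-automorphism of $\Omega$ that sends $x_0$ into $\cO$ preserves $\cO$, and thus fixes the coefficients of $\Pi$. In particular these coefficients lie in $k(x_0)$. They generate a subfield of index at most $n$, which by L\"uroth's theorem is $k(I(x_0))$ for some $I\in k(x)$ of degree at most $n$. Every $u\in\cO$ is the image of $x_0$ by a $k$-automorphism, so $I(u)=I(x_0)$. Hence $\deg I=n$, and $\cO$ is the set of conjugates of $x_0$ over $k(I(x_0))$. A function that is constant on $\cO$ therefore belongs to $k(I)$.

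Finally, let $K(x_0,y_0)=0$. The conjugates of $x_0$ over $k(y_0)$ lie in $\cO$, so that $I(x_0)=J(y_0)$ for some $J\in k(y)$. As $K$ is irreducible, $(I,J)$ is a pair of invariants.
\end{proof}

We call $I$ the \emph{minimal invariant}. The orbit only depends on the coefficients of $K$, so we may assume from now on that $k$ is a finitely generated subfield of $\cs$, and that $\Omega\subset\cs$.

Suppose that $\cO$ is finite, of size $n$. It is the fibre of the cover $I:\ps^1\to\ps^1$ over $z_0=I(x_0)$, which is not a branch point. Let $\cG$ be the monodromy group of this cover, acting transitively on $\cO$. It is also the Galois group of the equation $I(T)=z_0$ over $\bar k(z_0)$. Hence \emph{$\cG$ acts by automorphisms of the connected graph $\cO$, whose valency is at most $\Delta$.}

For $b\in\ps^1$, let $\sigma_b\in\cG$ be the monodromy of a small loop around $b$. It is defined up to conjugacy, and is trivial for all but finitely many $b$. Its cycles correspond to the poles of the invariant $1/(I-b)$ (of $I$, if $b=\infty$), and the length of a cycle is the order of the pole. If $c_b$ is the number of cycles, the Riemann--Hurwitz formula reads
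\begin{equation}\label{eq:RH}
\sum_b(n-c_b)=2n-2.
\end{equation}

\section{An example}\label{sec:ex}

Let $c=\cos\theta\ne\pm1$, and consider the conic
\[
K_\theta(x,y)=x^2+y^2-2cxy+c^2-1,
\]
parametrized by $(\cos\alpha,\cos(\alpha+\theta))$. The neighbours of $\cos\alpha$ are $\cos(\alpha\pm2\theta)$. The orbit is thus finite if and only if $\zeta=e^{2i\theta}$ is a root of unity. If $\zeta$ has order $m$, the minimal invariant is the Chebyshev polynomial $T_m$.

Now take two polynomials $U$ and $V$ of degree $q$ such that $K_\theta(U(x),V(y))$ is irreducible. This new kernel has degree $2q$, and its minimal invariant is $T_m\circ U$. Let us keep $q$ fixed and let $m$ grow. We observe three facts.
\begin{enumerate}
\item Up to a bounded number of exceptions, the points above $\pm1$ are double, and those above any other finite value are simple. Above $\infty$, the multiplicity is large.
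\item Most exceptions are created by the inner factor $U$, which has bounded degree. The outer factor $T_m$ has a Galois closure of genus zero.
\item Since $\zeta+1/\zeta=4c^2-2$, the root of unity $\zeta$ has degree at most $2$ over $\qs(c)$. This bounds $m$ in terms of $[\qs(c):\qs]$.
\end{enumerate}
The next three sections establish the counterparts of these facts for an arbitrary kernel. In these sections the orbit is finite, of size $n$, unless stated otherwise.

\section{Propagation of poles}\label{sec:poles}

For $b\in\ps^1$ and $m\ge1$, let $S_{b,m}\subset\cO$ be the set of fixed points of $\sigma_b^m$. It corresponds to the poles of $1/(I-b)$ whose order divides $m$. We set
\[
M=10^{12}\Delta^8.
\]

\begin{Proposition}\label{prop:dichotomy}
For every $b$ and every $m\le6$, either $S_{b,m}$ or its complement has at most $M$ elements.
\end{Proposition}

The proof combines an algebraic lemma and a lemma on graphs.

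\subsection{Poles rarely change their order}

\begin{Lemma}[{\bf The propagation lemma}]\label{lem:prop}
Let $Z\subset\cO\times\cO$ be a $\cG$-invariant set of cardinality $\delta n$. Then for every $m\ge1$,
\[
\sum_b \#\{(u,v)\in Z:\ u\in S_{b,m},\ v\notin S_{b,m}\}\le 4m\delta^2.
\]
\end{Lemma}

\begin{proof}
The left-hand side is additive in $Z$ and the right-hand side is superadditive, so we may assume that $Z$ is a single $\cG$-orbit. Then $Z$ is the fibre over $z_0$ of an irreducible component of the curve $I(x)=I(x')$. This component has bidegree $(\delta,\delta)$ in $\ps^1\times\ps^1$, so its normalization has genus $g\le(\delta-1)^2$. The first projection has degree $\delta$, and its ramification indices $\iota$ satisfy
\begin{equation}\label{eq:ram}
\sum(\iota-1)=2g-2+2\delta\le2\delta^2.
\end{equation}

The points of the normalization above $b$ correspond to the cycles of $\sigma_b$ on $Z$. Let $\mu(u)$ be the length of the cycle of $u$ in $\cO$. The cycle of $(u,v)$ has length $\operatorname{lcm}(\mu(u),\mu(v))=\iota\,\mu(u)$, where $\iota$ is the ramification index at the corresponding point. If $u\in S_{b,m}$ and $v\notin S_{b,m}$, then $\mu(u)$ divides $m$ and $\mu(v)$ does not. Hence $\iota\ge2$, and the cycle contains at most $\iota m\le 2m(\iota-1)$ pairs. We conclude using~\eqref{eq:ram}.
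\end{proof}

Note that the pairs of $Z$ may be arbitrarily far apart in the graph $\cO$.

\subsection{Small cuts in transitive graphs}

\begin{Lemma}\label{lem:graph}
Consider a finite connected vertex-transitive graph of valency at most $\Delta$, in which a sphere of radius $j$ has $s_j$ vertices. Let $S$ be a set of vertices, with complement $\bar S$, and let $C$ be a positive integer. Assume that for all $j\ge1$, at most $Cs_j^2$ pairs of $S\times\bar S$ are at distance $j$. Then
\[
\min(|S|,|\bar S|)\le 31104\,C^5\Delta^8.
\]
\end{Lemma}

\begin{proof}
The hypothesis is symmetric in $S$ and $\bar S$, so let $a=|S|\le|\bar S|$. Set
\[
\kappa=C\Delta^2,\qquad \ell=(36\kappa)^2C.
\]
The claimed bound is $24\kappa^2\ell$, and we assume that $a>24\kappa^2\ell$. Let $\partial S$ be the set of vertices of $S$ with a neighbour in $\bar S$, and define $\partial\bar S$ similarly. By the case $j=1$, both sets have at most $\kappa$ elements. Let $V(r)$ be the size of a ball of radius $r$, and let $R$ be the least integer such that $V(R)\ge2a$.

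\smallskip
\noindent\emph{The radius $R$ is large.} For each ordered pair of distinct vertices at distance at most $R$, share a unit weight equally between the geodesics that join them. Let each geodesic give its weight to each of its vertices except the last. By transitivity all vertices receive the same amount, which is at most $RV(R)$. A geodesic from $S$ to $\bar S$ has a non-final vertex in $\partial S$. Hence at most $\kappa RV(R)$ pairs of $S\times\bar S$ are at distance at most $R$. On the other hand, each vertex of $S$ belongs to at least $V(R)-a\ge V(R)/2$ such pairs. Therefore $a\le2\kappa R$, and in particular $R>2\ell$.

\smallskip
\noindent\emph{Balls of radius $\ell$ are small.} By minimality of $R$, we have $V(R-1)<2a\le4\kappa R$, and there is a geodesic of length $R$. Consider the balls of radius $\ell$ centred on it at the positions $0,\,2\ell+1,\,2(2\ell+1),\dots$ that do not exceed $R-1-\ell$. They are disjoint and lie in a ball of radius $R-1$. Their number is at least $(R-\ell)/(2\ell+1)\ge R/(6\ell)$. Thus
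\begin{equation}\label{eq:linear}
V(\ell)<24\kappa\ell.
\end{equation}

\smallskip
\noindent\emph{Balls of radius $\ell$ are large.} By~\eqref{eq:linear} we have $a>\kappa V(\ell)$. So some vertex $p\in S$ is at distance more than $\ell$ from $\partial S$, and the ball of radius $\ell$ around $p$ is contained in $S$. Likewise, $\bar S$ contains a ball of radius $\ell$, centred at some $p'$. Let $u_0,\dots,u_L$ be a geodesic from $p$ to $p'$, and let $1\le j\le\ell$. For each $i\in\{0,\dots,j-1\}$, the sequence $u_i,u_{i+j},u_{i+2j},\dots$ starts in $S$ and ends in $\bar S$. It thus provides a pair of $S\times\bar S$ at distance exactly $j$. These $j$ pairs are distinct, so that $j\le Cs_j^2$. Summing over $j$ gives
\[
V(\ell)\ge\sum_{j=1}^{\ell}\sqrt{j/C}\ge\frac23\,\ell\sqrt{\ell/C}=24\kappa\ell,
\]
which contradicts~\eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
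The pairs of $\cO$ at distance $j$ form a $\cG$-invariant set of cardinality $s_jn$. By Lemma~\ref{lem:prop}, the set $S_{b,m}$ satisfies the hypothesis of Lemma~\ref{lem:graph} with $C=24$. Finally, $31104\cdot24^5<10^{12}$.
\end{proof}

\section{The structure of invariants}\label{sec:structure}

We say that a rational function $A$ is \emph{flat} if the Galois closure of the cover $A:\ps^1\to\ps^1$ has genus $0$ or $1$. These functions are classified in~\cite{Pak}. Apart from a few sporadic ones, they are derived from power maps and from isogenies of elliptic curves.

\begin{Theorem}\label{thm:structure}
If a kernel has invariants, its minimal invariant can be written $I=A\circ U$, with $A,U\in\cs(x)$, where $A$ is flat and $\deg U\le10^{37}d^{48}$.
\end{Theorem}

If $n\le3000\Delta^2M$, we can take $U=I$. So we assume in this section that
\begin{equation}\label{eq:large}
n>3000\Delta^2M.
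\end{equation}

\subsection{The signature}

For $b\in\ps^1$, let $e_b$ be the least $m\le6$ such that $\sigma_b^m$ moves at most $M$ points. If there is none, let $e_b=\infty$. We write $\Sigma=\{b: e_b\ge2\}$, and call $(e_b)_{b\in\Sigma}$ the \emph{signature} of $I$.

\begin{Proposition}\label{prop:signature}
We have $\sum_{b\in\Sigma}(1-1/e_b)=2$. More precisely, the signature is one of
\[
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).
\]
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:dichotomy}, we have $|S_{b,m}|\le M$ whenever $m\le6$ and $m<e_b$. If $e_b$ is finite, all but at most $6M$ points thus lie in cycles of length exactly $e_b$. If it is infinite, all but at most $6M$ points lie in cycles of length at least $7$. Hence
\begin{equation}\label{eq:cycles}
|c_b-n/e_b|\le6M\quad\text{if } e_b<\infty,\qquad\qquad c_b\le n/7+6M\quad\text{if } e_b=\infty.
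\end{equation}
In particular, each $b\in\Sigma$ contributes more than $2n/5$ to~\eqref{eq:RH}, so that $|\Sigma|\le4$.

Now let $b\notin\Sigma$ be a branch point. Then $S_{b,1}$ is neither empty nor equal to $\cO$, so some edge leaves it. By Lemma~\ref{lem:prop}, applied to the set of adjacent pairs, there are at most $4\Delta^2$ such points $b$. Each contributes at most $M$ to~\eqref{eq:RH}.

Let $\chi=\sum_{b\in\Sigma}(1-1/e_b)$, and let $h$ be the number of infinite $e_b$. Combining~\eqref{eq:RH} and~\eqref{eq:cycles} gives
\[
2-\frac{2+4\Delta^2M+24M}{n}\ \le\ \chi\ \le\ 2+\frac h7+\frac{24M}{n}.
\]
By~\eqref{eq:large}, both fractions with denominator $n$ are less than $1/100$. As $60\chi$ is an integer, we get $\chi\ge2$. Observe that $\chi-h$ is a sum of numbers taken from $\{\frac12,\frac23,\frac34,\frac45,\frac56\}$.
\begin{itemize}
\item If $h=0$, then $\chi=2$, and this equation has the four solutions listed last.
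\item If $h=1$, then $1\le\chi-h<\frac76$, which forces $(2,2,\infty)$.
\item If $h=2$, then $\chi-h<\frac12$, which forces $(\infty,\infty)$.
\item If $h\ge3$, the upper bound contradicts $\chi\ge h$.\qedhere
\end{itemize}
\end{proof}

\subsection{The inner factor}\label{sec:blocks}

Let $\cN$ be the normal subgroup of $\cG$ generated by the conjugates of the elements $\sigma_b^{e_b}$, for all $b\in\ps^1$ such that $e_b$ is finite (including $e_b=1$). Each of these generators moves at most $M$ points.

We use the following classical fact. \emph{In a primitive permutation group of degree $q$ that does not contain the alternating group, every non-identity element moves at least $(\sqrt q-1)/2$ points.} It is due to Bochert for doubly transitive groups and to Babai~\cite{Babai} for the others; see~\cite[Secs.~5.3 and~5.4]{DM}.

\begin{Lemma}\label{lem:blocks}
The orbits of $\cN$ on $\cO$ have size at most $5M^3$.
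\end{Lemma}

\begin{proof}
Take an orbit of $\cN$ that is not a single point. Partition it into $q\ge2$ blocks of equal size $\beta$ (possibly $\beta=1$) that $\cN$ permutes primitively. One of the generators of $\cN$ acts non-trivially on the blocks. It moves every point of each block that it moves. Hence $2\beta\le M$, and it moves at most $M$ blocks.

Suppose that $q>(2M+1)^2$. Then the action on blocks contains the alternating group. Choose a prime $p$ with $M<p\le2M$. Some $\gamma\in\cN$ acts on the blocks as a $p$-cycle. After replacing $\gamma$ by a suitable power, we may assume that its order is a power of $p$. Since $p<q$, it preserves a block, and since $\beta<p$, it fixes the points of this block. But $\Delta<p$, so if $\gamma$ fixes a vertex, it fixes all its neighbours. By connectedness $\gamma$ is the identity, a contradiction. Thus $q\beta\le(2M+1)^2M/2\le5M^3$.
\end{proof}

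\begin{proof}[Proof of Theorem~\ref{thm:structure}]
As $\cN$ is normal, its orbits form a system of blocks for $\cG$. This system corresponds to a decomposition $I=A\circ U$, where $\deg U$ is the size of a block. By Lemma~\ref{lem:blocks}, $\deg U\le5M^3\le10^{37}d^{48}$.

The monodromy group $H$ of $A$ is a quotient of $\cG/\cN$. So the order $o_b$ of $\sigma_b$ in $H$ is at most $e_b$. By Proposition~\ref{prop:signature}, the genus $g$ of the Galois closure of $A$ satisfies
\[
2g-2=|H|\Big(-2+\sum_b(1-1/o_b)\Big)\le0.\qedhere
\]
\end{proof}

\section{A uniform bound and its consequences}\label{sec:uniform}

\subsection{Bounding the degree}\label{sec:bound}

We say that a field has \emph{degree at most $D$} if it is an extension of degree at most $D$ of some purely transcendental extension $\qs(t_1,\dots,t_r)$, with $r\ge0$.

\begin{Theorem}\label{thm:bound}
There is a computable function $N(d,D)$ with the following property. If $k$ has degree at most $D$, and the kernel $K\in k[x,y]$ has invariants, then its minimal invariant has degree at most $N(d,D)$.
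\end{Theorem}

The example of Section~\ref{sec:ex} shows that the dependence on $D$ cannot be removed.

We rely on Merel's theorem~\cite{Merel}, in the effective form due to Parent~\cite{Parent}. \emph{The order of the torsion subgroup of an elliptic curve over a number field of degree at most $D$ is bounded by a computable function of $D$.}

\begin{Lemma}\label{lem:torsion}
There is a computable function $\tau$ such that, for any field $L$ of degree at most $D$ and any elliptic curve $W$ over $L$, the finite subgroups of $L^*$ and of $W(L)$ have order at most $\tau(D)$.
\end{Lemma}

\begin{proof}
A root of unity of order $m$ in $L$ satisfies $\varphi(m)\le D$. Now let $\Lambda\subset W(L)$ be a finite subgroup, and write $L=\qs(t_1,\dots,t_r)(\vartheta)$. Specialize the $t_i$ to rational numbers, and $\vartheta$ to a root of its specialized minimal polynomial. Outside a proper algebraic subset of values of the $t_i$, a Weierstrass equation of $W$ remains defined and smooth, and the points of $\Lambda$ remain defined, distinct and of finite order. They then lie over a number field of degree at most $D$, and Merel's theorem applies.
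\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We prove that one can take
\[
N(d,D)=30M^3\,\tau\big(288\,D\,\Delta^{\Delta^{12}}\big).
\]
We may assume~\eqref{eq:large}, and use the notation of Section~\ref{sec:structure}. Recall that $I\in k(x)$. Composing it with a homography over $k$, we may assume that $\infty\notin\Sigma$. The number $e_b$ only depends on the multiplicities in $I^{-1}(b)$, so $\Sigma$ is stable under the Galois group of $\bar k$ over $k$. Its points thus lie in an extension $k_1$ of $k$ of degree at most $24$.

\smallskip
\noindent\emph{A cyclic cover.} Let $\nu\le6$ be the least common multiple of the finite $e_b$. Let $\pi:E\to\ps^1$ be the cyclic cover of degree $\nu$ defined over $k_1$ by
\[
w^\nu=\prod_{b\in\Sigma,\ e_b<\infty}(z-b)^{\nu/e_b}.
\]
For each of the six signatures, $E$ is irreducible, and $\pi$ has ramification index $e_b$ above every $b$ such that $e_b<\infty$. It is unramified above the other points. Let $E^\circ$ be obtained from $E$ by deleting the points above those $b$ for which $e_b=\infty$. For the first two signatures, $E^\circ$ is a projective line minus two points. For the other four, it is a complete curve of genus one. Choose $w_0\in E$ above $z_0$. With $w_0$ as origin, $E^\circ$ is an algebraic group.

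\smallskip
\noindent\emph{An isogeny.} Pull back the cover $I$ along $\pi$. The fibre above $w_0$ is again $\cO$, and the monodromy group is a normal subgroup $\cG^+$ of $\cG$, of index at most $\nu$. It has at most $6$ orbits on $\cO$, all of the same size. Let $\cO^+$ be the one that contains $x_0$. It is the fibre of $Y\to E$, where $Y$ is the normalized component of the curve $I(x)=\pi(w)$ that passes through $(x_0,w_0)$.

The monodromies of small loops around points of $E^\circ$ are exactly the $\cG$-conjugates of the $\sigma_b^{e_b}$ with $e_b$ finite, and these generate $\cN$. Let
\[
Y\longrightarrow W\longrightarrow E
\]
be the largest intermediate cover that is unramified above $E^\circ$. Its fibre above $w_0$ is therefore the set $\Lambda$ of $\cN$-orbits in $\cO^+$. We write $[u]$ for the $\cN$-orbit of $u$. By Lemma~\ref{lem:blocks},
\begin{equation}\label{eq:nLambda}
n\le6\,|\cO^+|\le30M^3|\Lambda|.
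\end{equation}
The part $W^\circ$ of $W$ above $E^\circ$ is a connected unramified cover of $\cs^*$ or of an elliptic curve. With $[x_0]$ as origin, it is thus a group of the same kind, and $W^\circ\to E^\circ$ is an isogeny with kernel $\Lambda$. The group $\cG^+$ acts on $\Lambda$ by translations. We write the group law additively.

\smallskip
\noindent\emph{Generators of $\Lambda$.} Let $\mathcal B$ be the ball of radius $11$ around $x_0$ in $\cO$. We claim that the points $[u]$, for $u\in\mathcal B\cap\cO^+$, generate $\Lambda$. The quotient of the graph $\cO$ by $\cG^+$ is connected and has at most $6$ vertices. So every vertex is within distance $5$ of $\cO^+$. Take a path from $x_0$ to a given point of $\cO^+$, and replace each of its vertices by a nearest vertex of $\cO^+$. Two consecutive terms $u,u'$ of the new sequence are at distance at most $11$. Choosing $\gamma\in\cG^+$ such that $\gamma u=x_0$, we get
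\[
[u']-[u]=[\gamma u'],\qquad\text{with }\gamma u'\in\mathcal B\cap\cO^+.
\]
Summing these differences proves the claim.

\smallskip
\noindent\emph{A field of definition.} Let $k_2$ be generated over $k_1$ by $w_0$ and the elements of $\mathcal B$. The ball has at most $\Delta^{12}$ elements. A neighbour of $u$ has degree at most $\Delta$ over $k(u)$, since its conjugates are also neighbours of $u$. Hence
\[
[k_2:k(x_0)]\le24\cdot6\cdot\Delta^{\Delta^{12}},
\]
and $k(x_0)$ has degree at most $D$.

The component $Y$ is defined over $k_2$, because it is the only one through the $k_2$-rational point $(x_0,w_0)$. The function field of $W$ is singled out in that of $Y$ by a Galois-invariant maximality property. So $W$ and the maps $Y\to W\to E$ are defined over $k_2$ as well. The origin of $W^\circ$ and the above generators of $\Lambda$ are images of the $k_2$-rational points $(u,w_0)$. Consequently, $\Lambda\subset W^\circ(k_2)$.

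If $W$ has genus one, it is an elliptic curve over $k_2$. Otherwise, $W^\circ$ becomes the multiplicative group over an extension of $k_2$ of degree at most $2$, in which its two missing points are rational. In both cases Lemma~\ref{lem:torsion} gives $|\Lambda|\le\tau(288D\Delta^{\Delta^{12}})$, and we conclude with~\eqref{eq:nLambda}.
\end{proof}

\subsection{The algorithm}\label{sec:algo}

From now on, $k$ is given explicitly as a finite extension of $\qs(t_1,\dots,t_r)$, of degree $D$. We no longer assume that the orbit is finite.

\begin{Theorem}\label{thm:algo}
There is an algorithm that decides whether a given kernel $K\in k[x,y]$ has invariants, and computes a minimal pair when it does.
\end{Theorem}

\begin{proof}
Let $R(u,T)=\Res_y(K(u,y),K(T,y))$. For $u$ transcendental over $k$, the roots of $R(u,\cdot)$ are $u$ and its neighbours. Define polynomials in $k(x_0)[T]$ as follows: $\Pi_0=T-x_0$, and $\Pi_{j+1}$ is the monic square-free part of $\Res_u(\Pi_j(u),R(u,T))$. The roots of $\Pi_j$ form the ball of radius $j$ around $x_0$.

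We compute these polynomials until $\Pi_{j+1}=\Pi_j$ or $\deg\Pi_j>N(d,D)$. In the second case there are no invariants, by Proposition~\ref{prop:orbit} and Theorem~\ref{thm:bound}. In the first case the orbit is finite, and $\Pi_j$ is the minimal polynomial of $x_0$ over $k(I(x_0))$. As in the usual proof of L\"uroth's theorem, any of its non-constant coefficients can be taken as $I(x_0)$. Then $J(y)$ is the average of $I$ over the roots of $K(\cdot,y)$.
\end{proof}

\subsection{Applications}\label{sec:appl}

\begin{Corollary}[{\bf Common composites}]
Let $F,G\in k(z)$ be non-constant, of degree at most $d$. The field $k(F)\cap k(G)$ can be computed. If $F$ and $G$ have a common composite, they have one of degree at most $d\,N(d,D)$.
\end{Corollary}

\begin{proof}
The irreducible polynomial $K$ such that $K(F,G)=0$ is a kernel, and $I\circ F=J\circ G$ holds exactly when $(I,J)$ is a pair of invariants. The intersection is thus $k$ or $k(I\circ F)$, where $I$ is the minimal invariant.
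\end{proof}

Next, consider a finite weighted set of steps in $\mathbb Z^2$, whose step polynomial $P(x,y)$ is a Laurent polynomial involving both variables. Following~\cite{BBM}, its orbit consists of the pairs that can be reached from $(x,y)$ by changing one coordinate at a time without changing the value of $P$.

\begin{Corollary}[{\bf Walks with large steps}]
One can decide whether a model with weights in $k$ has a finite orbit. If the steps lie in $[-m,m]^2$, a finite orbit has at most $2m\,N(2m,D)$ elements.
\end{Corollary}

\begin{proof}
The numerator $K$ of $1-tP(x,y)$ is linear in $t$ with coprime coefficients. It is therefore a kernel over $k(t)$, with $d=2m$, and $k(t)$ has degree at most $D$. Take $t=1/P(x,y)$ and $x_0=x$. The orbit of the model is then the set of pairs $(u,v)$ such that $u\in\cO$ and $K(u,v)=0$.
\end{proof}

The algebraicity proofs of~\cite{BBMR} need invariants, and also a \emph{decoupling} of some rational function $H(x,y)$, that is, an identity $H(x,y)=F(x)+G(y)$ on the curve $K=0$, with $F$ and $G$ rational. Once the orbit is known to be finite, the second condition can be tested~\cite{BH,Bu2}. This gives our last result.

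\begin{Corollary}
Let $K$ be a kernel, and let $H\in k(x,y)$ have a denominator prime to $K$. One can decide whether it is true that $K$ has invariants and $H$ has a decoupling.
\end{Corollary}

\begin{proof}
We first apply Theorem~\ref{thm:algo}. If the orbit is finite, consider the pairs $(u,v)$ with $u\in\cO$ and $K(u,v)=0$. Their coordinates generate a finite Galois extension $L$ of $k(z_0)$. A decoupling provides a solution in $L$ of the finite linear system $a_u+b_v=H(u,v)$. Conversely, given a solution, replace $a_u$ by the average of $\gamma^{-1}(a_{\gamma u})$ over the Galois group of $L$, and do the same for $b_v$. The new solution is equivariant. Thus $a_{x_0}\in k(x_0)$ and $b_{y_0}\in k(y_0)$ when $K(x_0,y_0)=0$, and this is a decoupling.
\end{proof}

\section{Final comments and questions}

\subsection{The true size of the bounds}
The exponent $48$ in Theorem~\ref{thm:structure} is presumably far from optimal. What is the right one? A good answer, combined with a direct torsion test in place of Merel's bound, could lead to a usable algorithm.

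\subsection{Decoupling with an infinite orbit}
We have not decided the existence of a decoupling when there are no invariants, a problem studied in~\cite{Bu2}. The poles of $F$ still propagate. However, they lie in special orbits, which need not be quotients of the generic orbit by a small finite group, and Lemma~\ref{lem:graph} no longer applies. Is the degree of $F$ computably bounded?

\subsection{Other curves, other fields}
We expect the same approach to compute the intersection of two subfields of any function field in one variable, with the Castelnuovo--Severi inequality replacing the bound $(\delta-1)^2$ in Lemma~\ref{lem:prop}. We have not written out the details. Positive characteristic, where ramification can be wild, seems to require new ideas.

\end{document}
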